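\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\D{{\mathbb D}}
\def\Ok{{\mathcal O}}
\def\I{{\mathcal I}}
\def\M{{\mathcal M}}
\def\E{{\mathcal E}}
\def\B{{\mathcal B}}
\def\m{{\mathfrak m}}
\def\dbar{\bar\partial}
\def\Sym{{\rm Sym}}
\def\End{{\rm End}}
\def\Ker{{\rm Ker\,}}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Spectral gaps of frustration-free ferromagnets]
{Spectral gaps of frustration-free ferromagnets and division with bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

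\begin{document}

\begin{abstract}
We classify the spectral gaps of frustration-free quantum spin systems with
permutation symmetric ground states, in terms of the singularities of the
scheme of product ground states. On $\Z^D$, $D\ge2$, the dynamical exponents
that occur are precisely $0$, $2$, and the rational numbers $\ge D$. We also
show that the gap of any frustration-free mean-field Hamiltonian is comparable
to a rational power of the number of spins. The proofs are based on a sharp
norm estimate for division by homogeneous polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=\C^{n+1}$, $n\ge1$, and let $h\ge0$ be an operator on $V^{\otimes r}$,
$r\ge2$. Given a connected graph $G$ with $N$ vertices, we put a copy of $V$ at
each vertex and form the Hamiltonian
$$
H_G=\sum h_{x_1\cdots x_r}
$$
on $V^{\otimes N}$, where the sum runs over all self-avoiding paths
$(x_1,\ldots,x_r)$ in $G$. Thus $r=2$ is the case of nearest neighbor
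interactions. The Hamiltonian is {\it frustration-free} if $\Ker H_G\neq0$, and
its {\it spectral gap} $\gamma_G$ is the smallest positive eigenvalue. A basic
problem is to read off from $h$ how $\gamma_G$ behaves when $G$ is large. If
$\gamma_G=L^{-z+o(1)}$ for boxes of side $L$ in $\Z^D$, then $z$ is called the
{\it dynamical exponent}.

Bravyi and Gosset, \cite{BG}, decided which frustration-free nearest neighbor
chains with $\dim V=2$ are gapped, and they posed the problem of extending the
classification to larger $V$. For general translation invariant interactions on
$\Z^2$ the existence of a gap is undecidable, \cite{CPW}, so one has to look for
classes that can be classified. In the gapless frustration-free case there are
general bounds of the type $z\ge2$, see \cite{GM,LL,MSW} for precise
statements, but they give no lower bound for the gap.

\smallskip

In this paper we solve the classification problem for ferromagnets, with no
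restriction on $\dim V$, on the range $r$, or on the symmetries of $h$. The
components of $h(v^{\otimes r})$ are forms of degree $r$ in $v\in V$. They
generate a homogeneous ideal $I$ and so define a subscheme $X\subset\P^n$, whose
points are the product ground states $v^{\otimes N}$. We say that $h$ is
{\it ferromagnetic} if
\begin{equation}\label{ferro}
\Ker h\subset\Sym^rV\quad\text{and}\quad X\ne\emptyset.
\end{equation}
These interactions were recently studied by Lastres and Moudgalya,
\cite{LM1,LM2}. Besides the Heisenberg model they include effective
Hamiltonians of random circuits with continuous symmetries. It is shown in
\cite{LM2} that the ground states are dual to the graded pieces of the quotient
by $I$, and that they are spanned by product states when $I$ is radical.\footnote{In
\cite{LM2} the word ferromagnetic is reserved for ground spaces spanned by
product states. We allow nonreduced $X$.} In the extreme case $X=\P^n$, the
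theorem of Caputo, Liggett, and Richthammer, \cite{CLR}, shows that $\gamma_G$
is comparable to the gap of the graph Laplacian. We know of no earlier estimate
of $\gamma_G$ for general $X$.

\smallskip

The answer involves an invariant of the singularities of $X$. Let $\I$ be the
analytic ideal sheaf of $X$, and let $\D(a,t)$ be the polydisc with center $a$
and radius $t$ in local coordinates. We say that $X$ {\it admits division with
exponent} $c$ if each point of $\P^n$ has a neighborhood, with a tuple $f$ of
generators of $\I$ and constants $C$ and $R\ge 1$, such that the following holds
for all $a$ in this neighborhood and all $t$ below a fixed positive bound: each
section $g$ of $\I$ over $\D(a,Rt)$ can be written $g=f\cdot u$ on $\D(a,t)$,
where $u$ is holomorphic and
\begin{equation}\label{local}
\sup_{\D(a,t)}|u|\le C\,t^{-c}\sup_{\D(a,Rt)}|g|.
\end{equation}
The {\it division exponent} $c(X)$ is the infimum of all such $c\ge1$, and
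$c(\emptyset):=0$. It does not depend on the embedding of $X$, see
Lemma~\ref{basic}.

If $0=\lambda_1<\lambda_2\le\cdots\le\lambda_N$ are the eigenvalues of the
combinatorial Laplacian of $G$, we let
$$
\lambda_G:=\lambda_2,\qquad \rho_G:=\frac1N\sum_{j\ge2}\frac1{\lambda_j}.
$$
We write $A\lesssim B$ if $A\le CB$ for some constant $C$, and $A\asymp B$ if
$A\lesssim B\lesssim A$.

\begin{thmA}
Assume that $h$ is ferromagnetic. Then $c=c(X)$ is a rational number, $c=1$ if
$X$ is smooth, and $c\ge2$ otherwise. For all sufficiently large connected
graphs $G$ with vertex degrees at most $\Delta$ the following estimates hold,
with constants that only depend on $h$ and $\Delta$.

\smallskip
\noindent (i) If $X$ is finite and reduced, then $\gamma_G\asymp1$.

\smallskip
\noindent (ii) If $X$ is smooth and $\dim X>0$, then $\gamma_G\asymp\lambda_G$.

\smallskip
\noindent (iii) If the scheme $X$ is not smooth, then
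\begin{equation}\label{singular}
N^{1-c}/\rho_G\lesssim\gamma_G\lesssim\min(\lambda_G,N^{1-c}).
\end{equation}

\smallskip
\noindent Every rational number $c\ge2$ occurs for some $h$ with $r=2$ and $I$
radical.
\end{thmA}

\begin{cor}\label{lattice}
Let $h$ be ferromagnetic and let $G$ be a box or a torus of side $L$ in $\Z^D$.
In case (i) we have $\gamma_G\asymp1$, and in case (ii) we have
$\gamma_G\asymp L^{-2}$. In case (iii),
$$
\gamma_G\asymp L^{-D(c-1)}\ \text{ if } D\ge3,\qquad
\frac{L^{-2(c-1)}}{\log L}\lesssim\gamma_G\lesssim L^{-2(c-1)}\ \text{ if } D=2.
$$
In particular, for $D\ge2$ the dynamical exponent exists, and the set of its
possible values is
$$
\{0,2\}\cup\{z\in\Q;\ z\ge D\}.
$$
Each value is attained by a nearest neighbor interaction whose ground states
are spanned by product states.
\end{cor}

Thus a ferromagnet on $\Z^D$, $D\ge 1$, is gapped if and only if $X$ is finite
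and reduced, and its gap never closes faster than a power of $L$.

\begin{remark}
For chains in case (iii) we get
$L^{-c}\lesssim\gamma_G\lesssim L^{-\max(2,c-1)}$. This gives the exact order
when $c=2$. We do not determine the exponent of chains with $c>2$, nor, in
general, the logarithmic factor when $D=2$.
\end{remark}

\begin{ex}
Since $\rho_G\le1/\lambda_G$, the number $\rho_G$ is bounded on a family of
expanders. There a ferromagnet with smooth $X$ is gapped, whereas one with
singular $X$ has a gap of order $N^{1-c}$, just as on $\Z^3$.
\end{ex}

\begin{ex}\label{node}
If $X$ is a hypersurface, then $c(X)$ is its maximal multiplicity, see
Section~\ref{exponent}. For instance, the $es\eta$ model of \cite{LM1,LM2} has
$V=\C^3$, $r=2$, and $I=(z_0z_2)$, so that $c=2$. On a torus its gap is of order
$L^{-2}$, $L^{-2}/\log L$, and $L^{-D}$ for $D=1$, $D=2$, and $D\ge3$,
respectively, see Section~\ref{proofA}. Hence the factor $\rho_G$ in
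\eqref{singular} cannot be removed.
\end{ex}

Our second result concerns systems where all spins interact. No hypothesis on
the kernel of $h$ is then needed.

\begin{thmB}
Let $h\ge0$ be any nonzero operator on $V^{\otimes r}$, and let
$H_N=\sum h_{x_1\cdots x_r}$ on $V^{\otimes N}$, where the sum runs over all
$r$-tuples of distinct indices. Then, for large $N$, the smallest positive
eigenvalue of $H_N$ is comparable to $N^{r-c}$, where $c$ is a rational number.
More precisely, $c$ is the division exponent of the subscheme
$\{T;\ h\,T^{\otimes r}=0\}$ of $\P(\End V)$.
\end{thmB}

Both theorems come from a statement about polynomials. We give the forms of
degree $N$ in $z_0,\ldots,z_n$ the Bombieri norm, for which the monomials are
orthogonal and $\|z^\alpha\|^2=\alpha!/N!$. Let $f=(f_1,\ldots,f_m)\ne0$ be
forms of degree $r$, generating the ideal $I$. Let $\kappa_N$ be the least
number such that each $g\in I$ of degree $N$ can be written $g=f\cdot u$, with
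$u$ of degree $N-r$ and $\|u\|\le\kappa_N\|g\|$.

\begin{thm}\label{division}
If $X\subset\P^n$ is the scheme defined by $f$, then $c(X)$ is rational and
$\kappa_N\asymp N^{c(X)/2}$ for large $N$.
\end{thm}

That $\kappa_N$ is bounded by some power of $N$ follows from H\"ormander's
division theorem, \cite[Theorem~7.6.11]{Hor}. The point here is the exact order.
For the upper bound we glue local solutions by solving a sequence of
$\dbar$-equations along a Hermitian free resolution on $\P^n$, as in
Andersson--Wulcan, \cite[Section~6]{AW1} and \cite[Section~4]{AW2}. To do this
without loss we use two tools from the proof of the Arveson--Douglas conjecture
by Ding, Fang, and Tang, \cite{DFT}: local division that is uniform in flat
families, and metrics on the resolution that are adapted to the scale
$N^{-1/2}$. We include proofs of the versions that we need.

Two further ingredients are new. The first is a comparison of $\kappa_N$ with a
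semialgebraic function, obtained by dividing in the graph of $f$; it gives the
lower bound and the rationality in Theorem~\ref{division}. The second is
Proposition~\ref{green}, which compares $H_G$ with its restriction to symmetric
tensors at the cost of the factor $\rho_G$ only.

Section~\ref{prel} contains the background material, and
Theorem~\ref{division} is proved in Section~\ref{global}. In
Section~\ref{surfaces} we construct varieties with a given exponent, and in
Section~\ref{symm} we prove the comparison estimate. Theorems~A and~B are
deduced in Sections~\ref{proofA} and~\ref{proofB}.

\section{Some preliminaries on forms and syzygies}\label{prel}

Let $S=\bigoplus S_N=\C[z_0,\ldots,z_n]$. We let $|\cdot|_R$ denote the supremum
norm on $\D_R:=\D(0,R)\subset\C^n$. Forms are dehomogenized by putting
$z=(1,\zeta)$.

\subsection{Symmetric tensors}\label{tensors}
Let $\Pi$ be the orthogonal projection of $V^{\otimes N}$ onto $\Sym^NV$. To a
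tensor $\psi$ we associate the form $z\mapsto\la z^{\otimes N},\psi\ra$, which
only depends on $\Pi\psi$. This gives a conjugate linear isometry between
$\Sym^NV$ and $S_N$, and tensor products correspond to products of forms. We
also have
\begin{equation}\label{fs}
\|g\|^2=\binom{N+n}{n}\int_{\P^n}\frac{|g(z)|^2}{|z|^{2N}},\qquad g\in S_N,
\end{equation}
where the integral is taken with respect to the normalized Fubini--Study volume.

Let $e_i$ be an orthonormal basis of $V^{\otimes r}$. The forms
$f_i(z)=\la z^{\otimes r},h^{1/2}e_i\ra$ generate the ideal $I$ of $h$. The
adjoint of
$$
\Phi_N:=h^{1/2}\otimes1\colon\ \Sym^NV\to V^{\otimes r}\otimes\Sym^{N-r}V
$$
takes $\sum e_i\otimes\psi_i$ to $\Pi\sum h^{1/2}e_i\otimes\psi_i$, so in terms
of forms it is the mapping $u\mapsto f\cdot u$. Therefore $K_N:=\Ker\Phi_N$
corresponds to $I_N^\perp$, cf.\ \cite{LM2}, and, if $I\ne0$,
\begin{equation}\label{sing}
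\min\big\{\|\Phi_N\psi\|;\ \psi\in\Sym^NV,\ \psi\perp K_N,\ \|\psi\|=1\big\}
=1/\kappa_N.
\end{equation}

\subsection{The division exponent}\label{exponent}
Since $C$ and $R$ are at our disposal, condition \eqref{local} depends neither on
the local generators nor on the coordinates, and the polydiscs may be replaced by
balls. It makes sense for a subspace of any complex manifold. Outside $X$ it
holds with $c=0$.

\begin{lma}\label{basic}
(i) For $c\ge1$, condition \eqref{local} at $x\in X$ only depends on the germ
of the complex space $X$ at $x$. It holds with $c=1$ if this germ is smooth.

\smallskip
\noindent (ii) If $0\ne\I_x\subset\m_x^k$ and \eqref{local} holds at $x$, then
$c\ge k$.

\smallskip
\noindent (iii) If $X$ is not smooth, then $c(X)\ge2$.
\end{lma}

\begin{proof}
Up to a change of coordinates, any local embedding arises from a minimal one by
adding, finitely many times, a new variable $w$ and the equation $w=0$. So let
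us compare $\I$ with $\I+(w)$. Assume that \eqref{local} holds for $\I$, and
consider a center $(a,b)$. If $|b|>2t$ we just divide by $w$. If $|b|\le2t$ and
$R\ge4$ we write $g(\zeta,w)=g(\zeta,0)+wg_1$, where
$|g_1|\lesssim t^{-1}\sup|g|$ by the maximum principle, and apply
\eqref{local} to $g(\zeta,0)$. The converse follows by restriction to $w=0$. The
ideal of a smooth germ in its minimal embedding is zero, and so (i) is proved.

For (ii), take $g\in\I_x\setminus\m_x\I_x$. If $g=f\cdot u$, then
$g=f\cdot u(x)$ in $\I_x/\m_x\I_x$, so that $|u(x)|\gtrsim1$, whereas
$g=O(t^k)$ on $\D(x,Rt)$. Finally, (iii) follows from (i) and (ii), since the
ideal of a minimal embedding is contained in $\m_x^2$.
\end{proof}

We will use the well-known fact that
\begin{equation}\label{poly}
|Q|_1\,|u|_1\lesssim|Qu|_2
\end{equation}
for holomorphic $u$ and polynomials $Q$ of bounded degree. To see this,
normalize so that $|Q|_1=1$. Each $\zeta\in\overline\D_1$ is the center of a
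small circle, in some complex line, on which $Q\ne0$; now apply the maximum
principle and compactness in $(Q,\zeta)$. Near a point where a polynomial $Q$
has multiplicity $k$, Cauchy's estimate gives $\sup_{\D(a,t)}|Q|\gtrsim t^k$. By
\eqref{poly} and Lemma~\ref{basic}~(ii), the division exponent of a hypersurface
is therefore its maximal multiplicity.

\subsection{Linear resolutions}\label{linear}
Let $\M$ be the set of all graded submodules $M\subset S^m$ with a given Hilbert
function. It is a closed subset of a countable product of Grassmannians, and
hence compact and metrizable. The monomial modules in $\M$ form a closed subset.
This subset is discrete, because a member of $\M$ that agrees with $M$ up to the
degrees of the generators of $M$ contains $M$, and thus equals $M$. It is
therefore finite, cf.\ \cite{Mac}. The Castelnuovo--Mumford regularity of $M$ is
at most that of its initial module, so there is a common bound $d$ for the
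regularity of all $M\in\M$.

By \cite{EG} the truncation $M_{\ge d}$ then has a finite linear resolution
$$
\cdots\stackrel{p_2}{\longrightarrow}S\otimes E_1
\stackrel{p_1}{\longrightarrow}S\otimes E_0
\stackrel{p_0}{\longrightarrow}M_{\ge d}\subset S^m.
$$
Here $E_0=M_d$, and $E_{k+1}$ is the kernel of $p_k$ on $S_1\otimes E_k$. Thus
$$
E_k=E_k(M)\subset W_k:=S_1^{\otimes k}\otimes S_d^m,
$$
and $p_k(z)\colon E_k\to E_{k-1}$ is evaluation of the first factor at $z$; we
let $E_{-1}=\C^m$. We give $W_k$ the unitarily invariant norm induced by the
Bombieri norms. The dimensions of the $E_k$ are determined by the Hilbert
function. Since kernels of constant dimension vary continuously, it follows by
induction that $E_k(M)$ depends continuously on $M\in\M$.

An invertible matrix $A$ acts on $S^m$ and on $W_k$ by substitution, and we have
\begin{equation}\label{equiv}
M\circ A\in\M,\quad E_k(M\circ A)=E_k(M)\circ A,\quad
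p_k(z)(e\circ A)=(p_k(Az)e)\circ A,
\end{equation}
where the action on $E_{-1}$ is trivial.

\subsection{Uniform local division}
After dehomogenization the $p_k$ form an exact complex of analytic sheaves on
$\C^n$, and the image of $p_0$ is the sheaf generated by $M$. The next lemma is
a version of \cite[Theorem~C]{DFT}; a related compactness argument appears in
\cite{BD}.

\begin{lma}\label{uniform}
Given $\M$ and $R\ge1$ there are $R'\ge R$ and $C$ such that the following holds
for all $M\in\M$ and $k\ge0$. If $v$ is a section over $\D_{R'}$ of the image
sheaf of $p_k$, then $v=p_ku$ on $\D_R$ for a holomorphic $E_k(M)$-valued $u$
with $|u|_R\le C|v|_{R'}$.
\end{lma}

\begin{proof}
By compactness it is enough to consider $M$ close to a fixed $M^0$, with
mappings $p_k^0$. For a polyradius $s$, let $\B$ be the Banach algebra of power
series $\sum a_\alpha\zeta^\alpha$ with the norm $\sum|a_\alpha|s^\alpha$. We
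claim that, for a suitable $s$ with all $s_i\ge R$, there are $\B$-bounded linear
mappings $\sigma_k$ of polynomial vectors such that
$p^0_k\sigma_kp^0_k=p^0_k$.

Take a Gr\"obner basis of the polynomial image of $p_k^0$, for the order that
compares the $\zeta^\alpha$ lexicographically and breaks ties by position.
Rescale the basis vectors of the target suitably, and then choose
$s_1\gg\cdots\gg s_n\gg R$, the same for all $k$. We can thus arrange that the
leading term of each element of the Gr\"obner basis has at least twice the norm
of the sum of its other terms. Assign to each monomial in the initial module one
basis element whose leading term divides it. One round of the division
algorithm, applied to all terms at once, is then linear. It produces quotients
that are bounded by a constant times the norm of the dividend, and a new
dividend of at most half that norm. We get $\sigma_k$ by summing the quotients
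and expressing the Gr\"obner basis in the columns of $p_k^0$.

Let $\theta=\sigma_{k+1}(1-\sigma_kp_k^0)$. By exactness,
$$
1=\sigma_kp_k^0+p_{k+1}^0\theta
$$
on polynomials, and hence on $\B\otimes E_k(M^0)$. For $M$ close to $M^0$ we
identify $E_j(M)$ with $E_j(M^0)$ by orthogonal projection. Then $p_j$ is close
to $p_j^0$ in operator norm, so that
\begin{equation}\label{contract}
\|u-p_{k+1}\theta u\|_\B\le\|\sigma_k\|\,\|p_ku\|_\B+\tfrac12\|u\|_\B.
\end{equation}
Let $R'=2\max s_i$. Then $\|v\|_\B\lesssim|v|_{R'}$, and by Cartan's Theorem~B
the equation $p_ku=v$ has a solution in $\B\otimes E_k$. If $u$ is a solution,
so is $u-p_{k+1}\theta u$. By repeated use of \eqref{contract} we arrive at a
solution with $|u|_R\lesssim\|u\|_\B\lesssim|v|_{R'}$.
\end{proof}

\section{Global division problems with bounds}\label{global}

In this section $f$, $I$, $X$, and $\kappa_N$ are as in Theorem~\ref{division}.
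For a unitary matrix $U$ and $0<t\le1$ we let
\begin{equation}\label{chart}
A=U\,{\rm diag}(1,t,\ldots,t),\qquad g^A(\zeta):=g(A(1,\zeta)).
\end{equation}
On each fixed polydisc, the charts $\zeta\mapsto[A(1,\zeta)]$ multiply distances
by a factor comparable to $t$. As $\P^n$ is compact, $X$ thus admits division
with exponent $c$ if and only if there is an $R$ such that, for all $U$ and all
small $t$, each section $g$ over $\D_R$ of the sheaf generated by $f^A$ can be
written
\begin{equation}\label{scaled}
g=f^A\cdot u\ \text{ on }\D_1,\qquad |u|_1\lesssim t^{-c}|g|_R.
\end{equation}

\begin{prop}\label{glue}
If $X$ admits division with exponent $c$, then $\kappa_N\lesssim N^{c/2}$.
\end{prop}

\begin{proof}
Let $M\subset S^m$ be the module of syzygies of $f$, and let $d$, $E_k$, $p_k$
be as in Section~\ref{linear}. Consider the vector bundles
$$
F_{-1}=\C^m\otimes\Ok(N-r),\qquad F_k=E_k\otimes\Ok(N-r-d-k),\quad k\ge0,
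$$
over $\P^n$. The mappings $p_k\colon F_k\to F_{k-1}$, followed by
$p_{-1}:=f\colon F_{-1}\to\Ok(N)$, give an exact complex of sheaves. Let
$t=\beta N^{-1/2}$, where the constant $\beta$ will be chosen shortly, and assume
that $N$ is large.

\smallskip

We first define the metrics, cf.\ \cite[Theorem~D]{DFT}. The line bundles carry
their Fubini--Study metrics. For $a\in\P^n$, let $\pi_a$ be the orthogonal
projection onto the line $a$, and put
$$
A_a=\pi_a+t(1-\pi_a),\qquad |e|_a=\|e\circ A_a\|,\quad e\in E_k.
$$
Since $A_az=z$ for $z\in a$, it follows from \eqref{equiv} that the $p_k$ are
pointwise bounded, uniformly in $t$. We have
$$
e\circ A_b=(e\circ A_a)\circ(A_a^{-1}A_b),\qquad
A_a^{-1}A_b=1+(1-t)A_a^{-1}(\pi_b-\pi_a),
$$
and $\|A_a^{-1}\|=1/t$. This has two consequences. First, $|\cdot|_a$ and
$|\cdot|_b$ are comparable when the distance between $a$ and $b$ is $O(t)$.
Second, in a basis of $E_k$ that is orthonormal at $a$, the first and second
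derivatives of the metric at $a$ are $O(t^{-1})$ and $O(t^{-2})$, respectively.
The curvature of the trivial bundle $E_k$ with this metric is therefore bounded
by $Ct^{-2}=CN/\beta^2$, with $C$ independent of $t$.

We now fix $\beta$ so large that, for all $k$ and all large $N$, the curvature of
$F_k\otimes K_{\P^n}^{-1}$ is at least $N/2$ times that of $\Ok(1)$ in the sense
of Nakano. By the H\"ormander--Nakano theorem, \cite[Chapter~VIII]{Dem}, each
$\dbar$-closed $F_k$-valued $(0,j)$-form $\alpha$ in $L^2$, $j\ge1$, can then be
written
\begin{equation}\label{l2}
\alpha=\dbar\eta,\qquad\|\eta\|_{L^2}\lesssim t\|\alpha\|_{L^2}.
\end{equation}

Choose $U$ so that its first column $z_a$ lies on the line $a$. Then the matrix
in \eqref{chart} is $A=A_aU$, so $|e|_a=\|e\circ A\|$. Let $\ell(z)=\la z,z_a\ra$.
Since $Nt^2$ is constant, the sections $\ell^j$ of $\Ok(j)$, $0\le j\le N$, have
pointwise norm comparable to $1$ on any ball $B(a,st)$ with $s$ fixed. We use
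them as frames, and apply Lemma~\ref{uniform} to $M\circ A$. The conclusion is
that for each $s$ there is an $s'\ge s$ with the following property.

\smallskip
\noindent $(*)$ {\it A holomorphic section of $\Ker p_{k-1}$ over $B(a,s't)$,
$k\ge 0$, has a holomorphic preimage under $p_k$ over $B(a,st)$, with a bound in
the supremum norms that is uniform in $a$ and $N$.}
\smallskip

Next we construct a smooth solution. Let $g\in I_N$. Take a maximal
$t$-separated set $\{a_i\}$ in $\P^n$, and a partition of unity $\chi_i$ with
supports in $B(a_i,2t)$ and $|d\chi_i|\lesssim1/t$. Call $J=(i_0,\ldots,i_k)$ a
simplex if the supports of the $\chi_{i_j}$ have a common point; the centers are
then within distance $4t$ of each other. Put $s_n=3$ and $s_{k-1}=s_k'+4$. By
hypothesis there are holomorphic sections $u_i$ of $F_{-1}$ over $B(a_i,s_0t)$
with $f\cdot u_i=g$. By induction over $k\le n$ we find, for each simplex $J$, a
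holomorphic section $u_J$ of $F_{k-1}$ over $B(a_{i_0},s_kt)$ such that
$$
p_{k-1}u_J=\sum_{j=0}^k(-1)^ju_{i_0\cdots\widehat{i_j}\cdots i_k}.
$$
Indeed, the right hand side is defined on $B(a_{i_0},s_k't)$, and it is
annihilated by $p_{k-2}$ because of the previous step, so $(*)$ applies. For a
fixed large $s$ we have, for $0\le k\le n$,
$$
\sup|u_J|\lesssim t^{-c}\sup_{B(a_{i_0},st)}|g|.
$$
Define the $F_{k-1}$-valued $(0,k)$-forms
$$
w_k=\sum_J\chi_{i_0}\,\dbar\chi_{i_1}\wedge\cdots\wedge\dbar\chi_{i_k}\,u_J,
\qquad0\le k\le n.
$$
Since $\sum\chi_i=1$ and $\sum\dbar\chi_i=0$, we have $f\cdot w_0=g$ and
$p_{k-1}w_k=\dbar w_{k-1}$ for $k\ge 1$. The balls $B(a_i,2st)$ have bounded
overlap, so by the submean value inequality
$$
\|w_k\|_{L^2}\lesssim t^{-c-k}\|g\|_{L^2}.
$$

Finally we correct $w_0$, cf.\ \cite[Section~4]{AW2}. Starting with
$\eta_{n+1}=0$, we use \eqref{l2} to solve
$$
\dbar\eta_k=w_k-p_k\eta_{k+1},\qquad
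\|\eta_k\|_{L^2}\lesssim t^{-c-k+1}\|g\|_{L^2},
$$
for $k=n,\ldots,1$. The right hand side is $\dbar$-closed for degree reasons when
$k=n$, and for $k<n$ because $\dbar w_k=p_kw_{k+1}=p_k\dbar\eta_{k+1}$. In the
same way $u=w_0-p_0\eta_1$ is holomorphic, and thus a tuple of forms of degree
$N-r$. We have $f\cdot u=g$, and $\|u\|\lesssim t^{-c}\|g\|$ by \eqref{fs}.
\end{proof}

The best constant in \eqref{scaled} is defined in terms of infinite-dimensional
spaces, so there is no obvious reason for it to behave like a power of $t$. We
will replace it by the constant in an approximate division problem of bounded
degree.

\begin{proof}[Proof of Theorem~\ref{division}]
Let $d$ be the number in Section~\ref{linear} for the Hilbert function of $I$.
With $A$ as in \eqref{chart}, let $b_1,\ldots,b_l$ be an orthonormal basis of
$I_d\circ A$; we use the same letters for the dehomogenizations. By
Lemma~\ref{uniform} there are $R_1$ and $C_1$, independent of $A$, such that each
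section $g$ over $\D_{R_1}$ of the sheaf generated by $f^A$ can be written
\begin{equation}\label{bdiv}
g=\sum b_iv_i\ \text{ on }\D_1,\qquad\sum|v_i|_1\le C_1|g|_{R_1}.
\end{equation}
Let $\epsilon=1/(2C_1)$, and let $k$ be an integer to be chosen below. Define
$\mu(t)\in[0,\infty]$ as the infimum of all $\mu>0$ with the following property:
for each unitary $U$ and each $b\in I_d\circ A$ with $\|b\|=1$, there is a tuple
$u$ of polynomials of degree at most $k$ such that
\begin{equation}\label{approx}
|u|_1\le\mu,\qquad|b-f^A\cdot u|_{R_1}\le\epsilon.
\end{equation}
By the Tarski--Seidenberg theorem, the set of such pairs $(t,\mu)$ is
semialgebraic.

\smallskip
\noindent{\bf Claim 1}: {\it If $\mu>\mu(t)$, then each $g$ as in \eqref{bdiv}
can be written $g=f^A\cdot u$ on $\D_1$ with $|u|_1\le2C_1\mu|g|_{R_1}$.}

\smallskip
Let $u_j$ satisfy \eqref{approx} for $b=b_j$, and apply \eqref{bdiv} to the
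error. We get
$$
b_j=f^A\cdot u_j+\sum_ib_iv_{ij},\qquad\sum_i|v_{ij}|_1\le1/2.
$$
Repeated substitution of this identity into \eqref{bdiv} yields a geometric
series, and the claim follows. Taking $g=b_1$ we see in particular that
$\mu(t)\gtrsim1$.

\smallskip
\noindent{\bf Claim 2}: {\it One can choose $k$ so that
$\mu(N^{-1/2})\lesssim\kappa_N$ for all large $N$.}

\smallskip
Let $t=N^{-1/2}$. If $P$ is a form of degree $N'\le N$ and
$P^A=\sum P_\alpha\zeta^\alpha$, then by unitary invariance
$$
\|P\|^2=\sum_\alpha|P_\alpha|^2\,\alpha!\,
\frac{N^{|\alpha|}(N'-|\alpha|)!}{N'!}.
$$
The last factor is at least $1$, so $|P^A(\zeta)|\le e^{|\zeta|^2/2}\|P\|$ by the
Cauchy--Schwarz inequality. The same factor is bounded if $N'=N$ and
$|\alpha|\le d$. Given a unit vector $b\in I_d\circ A$, define $g\in I_N$ by
$g\circ A=z_0^{N-d}b$. Then $\|g\|\lesssim1$, so $g=f\cdot u$ with
$\|u\|\lesssim\kappa_N$. Hence
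$$
b=f^A\cdot u^A,\qquad|u^A|_R\lesssim\kappa_N\ \text{ for each fixed }R.
$$

We cannot simply truncate $u^A$, since the error would be of size $\kappa_N$.
Instead we consider the graph
$$
M=\big\{\big((f\circ A)\cdot y,\ \kappa_N^{-1}z_0^ry\big);\ y\in S^m\big\}
\subset S^{1+m}.
$$
It is isomorphic to $S(-r)^m$, so its Hilbert function is independent of $A$ and
$N$. Let $d'$ be the corresponding number from Section~\ref{linear}. The pair
$v=(b,u^A/\kappa_N)$ is a section of the sheaf generated by $M$, and it is
uniformly bounded on each fixed polydisc. By Lemma~\ref{uniform}, $v=p_0w$ on
$\D_{2R_1}$, where $w$ takes values in $M_{d'}$ and $|w|_{2R_1}\lesssim1$.

Let $w'$ be the Taylor polynomial of $w$ of degree $k-d'$. By Cauchy's estimates
we can fix $k$, independently of $U$, $N$, and $b$, so that
$|v-p_0w'|_{R_1}\le\epsilon$. Now $p_0w'$ has degree at most $k$ and belongs to
the dehomogenization of $M$. It is therefore of the form
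$(f^A\cdot u',u'/\kappa_N)$, where $u'$ has degree at most $k$. This $u'$
satisfies \eqref{approx} with $\mu\lesssim\kappa_N$, and Claim~2 is proved.

\smallskip
The set where $\mu(t)<\infty$ is semialgebraic and accumulates at $0$, so it
contains an interval $(0,t_0)$. A positive semialgebraic function has a Puiseux
expansion at $0$, see \cite{BCR}. Hence $\mu(t)\asymp t^{-c}$ for small $t$, with
$c\ge0$ rational. By Claim~1 and \eqref{scaled}, $X$ admits division with
exponent $c$, and by Claim~2, $\kappa_N\gtrsim N^{c/2}$. Proposition~\ref{glue}
now shows that $\kappa_N\asymp N^{c/2}$, and also that no smaller exponent is
admitted. If $X$ is empty, then $c=0$, and otherwise $c\ge1$ by
Lemma~\ref{basic}~(ii). In both cases $c=c(X)$.
\end{proof}

\section{Singularities with prescribed exponent}\label{surfaces}

We obtain our examples by gluing two planes along a finite scheme. The syzygies
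of that scheme then appear among the equations of a reduced variety, much as for
the Rees-like algebras in \cite{MP}.

\begin{prop}\label{realize}
For each rational $c\ge2$ there is a reduced projective surface $X$, with one
singular point, such that $c(X)=c$.
\end{prop}

\begin{proof}
Write $c-1=2k-j/l$ with integers $k,l\ge1$ and $0\le j\le kl$; this is possible
since the intervals $[k,2k]$ cover $[1,\infty)$. In $\C^2$, with coordinates
$\zeta=(x,y)$, let $Q_1=y^k$, $Q_2=(y-x^l)^k$, and
$$
\varphi=\begin{pmatrix}Q_1&x^j\\0&Q_2\\x^{2kl}&0\end{pmatrix},\qquad
F=\big(-x^{2kl}Q_2,\ x^{2kl+j},\ Q_1Q_2\big).
$$
The entries of $F$ are the signed maximal minors of $\varphi$, and they define a
scheme $Z$ supported at the origin. By the Hilbert--Burch theorem,
\cite[Theorem~20.15]{Eis}, $\varphi$ is injective and its image is the sheaf of
syzygies of $F$.

Let $X$ consist of two copies of $\P^2$ glued along $Z$, that is, $X$ is the
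relative spectrum of $\Ok_{\P^2}\times_{\Ok_Z}\Ok_{\P^2}$. It is reduced, and it
is projective since it is finite over $\P^2$. It has one singular point, and over
$\C^2$ it is isomorphic to
$$
\{w=0\}\cup\{w=F(\zeta)\}\subset\C^2_\zeta\times\C^3_w.
$$
By Lemma~\ref{basic} we may compute $c(X)$ in this model, near the origin. The
functions
\begin{equation}\label{gens}
w_i(w_{i'}-F_{i'}),\quad1\le i,i'\le3,\qquad\text{and the two entries of }
w^T\varphi,
\end{equation}
vanish on $X$. The argument below shows in particular that they generate its
ideal sheaf.

\smallskip

We first claim that, for $a=(a_1,a_2)$ near $0$ and holomorphic $u=(u_1,u_2)$,
\begin{equation}\label{phiest}
\sup_{\D(a,t)}|u|\lesssim t^{1-c}\sup_{\D(a,2t)}|\varphi u|.
\end{equation}
For a polynomial $Q$ let $[Q]=\sup_{\D(a,t)}|Q|$, and let
$\delta=\max(t,|a_1|^l)$. Then $[Q_1]\ge\max(t,|a_2|)^k$ and
$[Q_2]\ge\max(t,|a_2-a_1^l|)^k$, so that
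$$
[Q_i]\ge t^k,\qquad[Q_1][Q_2]\gtrsim t^k\delta^k,\qquad[x^j]\lesssim\delta^{j/l}.
$$
If $v=\varphi u$, then $Q_2u_2=v_2$ and $Q_1Q_2u_1=Q_2v_1-x^jv_2$. By \eqref{poly}
the ratio of the two suprema in \eqref{phiest} is at most a constant times
$$
\frac1{[Q_1]}+\frac1{[Q_2]}+\frac{[x^j]}{[Q_1][Q_2]}
\lesssim t^{-k}+t^{-k}\delta^{j/l-k}\lesssim t^{j/l-2k},
$$
which proves \eqref{phiest}.

Now let $g$ vanish on $X$, with $|g|\le1$ on $\D((a,b),Rt)$, where $R$ is a large
constant. Let $K$ be a Lipschitz constant, in the maximum norm, for the tuples
$w$ and $w-F$ near the origin. Call the sheet defined by one of these tuples
{\it near} if the tuple has norm at most $2Kt$ at $(a,b)$. If a sheet is not
near, then one entry of its tuple has modulus at least $Kt$ on $\D((a,b),t)$. If
it is near, then by integration along segments in the $w$-variables we can write
$g$ as a combination of the entries of its tuple, with coefficients $O(1/t)$.
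Unless both sheets are near, $g$ is therefore a combination of the products
$w_i(w_{i'}-F_{i'})$ with coefficients $O(t^{-2})$.

If both sheets are near, we first write $g=\sum w_ig_i$ on $\D((a,b),Rt/2)$, with
$g_i=O(1/t)$. We then write
$$
g_i=v_i(\zeta)+\sum_{i'}(w_{i'}-F_{i'})g_{ii'},\qquad
v_i(\zeta)=g_i(\zeta,F(\zeta)),
$$
on $\D((a,b),2t)$, with $g_{ii'}=O(t^{-2})$. Since
$F\cdot v=g(\zeta,F(\zeta))=0$ we have $v=\varphi u$ on $\D(a,2t)$, and
$u=O(t^{-c})$ on $\D(a,t)$ by \eqref{phiest}. Thus $g$ is a combination of the
functions \eqref{gens} with coefficients $O(t^{-c})$, and so $c(X)\le c$.

\smallskip

For the opposite inequality take $a=(t^{1/l},0)$, $u^0=(x^j,-Q_1)$, and
$$
g=w^T\varphi u^0=-w_2Q_1Q_2+w_3x^{2kl+j}.
$$
For any fixed $R$ we have $g=O(t^{2k+1})$ on $\D((a,0),Rt)$. Assume that
$g=w^T(\varphi u+B(w-F))$ near $(a,0)$, for a holomorphic vector $u$ and a
holomorphic matrix $B$. Differentiating with respect to $w$ we find that
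$\varphi(u-u^0)=BF$ at the point $(a,0)$. The largest minor of $\varphi(a)$ is
comparable to $|F(a)|\ne0$, so Cramer's rule gives $|u-u^0|\lesssim|B|$ at this
point. Hence $|u|+|B|\gtrsim|u^0(a)|=t^{j/l}$, and thus $c(X)\ge2k+1-j/l=c$.
\end{proof}

\section{Symmetrization and Green functions}\label{symm}

From now on $G$ is a large connected graph with vertices $1,\ldots,N$ and degrees
at most $\Delta$. A permutation $\pi$ acts on $V^{\otimes N}$ by moving the factor
at $x$ to $\pi(x)$. For an edge $e$ we let $\tau_e$ be the transposition of its
endpoints, and
$$
\E(\psi):=\sum_e\|\tau_e\psi-\psi\|^2.
$$

Given a tuple $x=(x_1,\ldots,x_j)$ of distinct vertices, let $\Pi_x$ be the
average of all permutations $\pi$ such that $\pi(x_i)=i$ for $i\le j$. It moves
the factors at $x$ to the front and symmetrizes the others. We have
$\|\Pi_x\|\le1$, $\Pi_\emptyset=\Pi$, and
\begin{equation}\label{rules}
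\Pi_x=\frac1{N-j}\sum_{y\notin x}\Pi_{(x,y)},\qquad
\Pi_x\,\sigma=\Pi_{\sigma^{-1}x}
\end{equation}
for each permutation $\sigma$. In particular,
$\Pi_x\Pi_{x'}^*=\Pi_{\sigma x}\Pi_{\sigma x'}^*$, so this operator only depends
on which entries of $x$ and $x'$ coincide.

The following estimate lets us trade a local interaction for a mean-field one.
Its role is similar to that of Dyson's lemma for the dilute Bose gas, \cite{Dy}.

\begin{prop}\label{green}
For each vertex $v$, let $x(v)$ be a self-avoiding path with $r$ vertices that
starts at $v$. Then
$$
\Big\|\Pi\psi-\frac1N\sum_v\Pi_{x(v)}\psi\Big\|^2\lesssim\frac{\rho_G}N\,\E(\psi),
\qquad\psi\in V^{\otimes N},
$$
with a constant that only depends on $r$ and $\Delta$.
\end{prop}

\begin{proof}
Let $x^j(v)$ consist of the first $j$ vertices of $x(v)$. By \eqref{rules} the
average of the $\Pi_{x^1(v)}$ is $\Pi$. It is therefore enough to prove, for
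$2\le j\le r$, that
\begin{equation}\label{step}
\Big\|\sum_v\big(\Pi_{x^j(v)}-\Pi_{x^{j-1}(v)}\big)\psi\Big\|^2
\lesssim N\rho_G\,\E(\psi).
\end{equation}

Orient the edges, and let $\nabla_eF$ be the increment of a function $F$ along
$e$. Let $\Gamma_v$ be the Green function with pole at $v$, i.e., the function
with mean value zero whose Laplacian is $\delta_v-1/N$. Then
\begin{equation}\label{greenid}
F(v)-\frac1N\sum_yF(y)=\sum_e\nabla_e\Gamma_v\,\nabla_eF,\qquad
\sum_v\Gamma_v=0,\qquad\sum_{v,e}|\nabla_e\Gamma_v|^2=N\rho_G.
\end{equation}
The last sum is $\sum_v\Gamma_v(v)$, the trace of the inverse Laplacian. We apply
the first identity to the vector-valued function
$$
F_v(y)=\begin{cases}\Pi_{(x^{j-1}(v),y)}\psi,&y\notin x^{j-1}(v),\\
\Pi_{x^j(v)}\psi,&y\in x^{j-1}(v).\end{cases}
$$
In view of \eqref{rules} we get
\begin{equation}\label{double}
\Big(1-\frac{j-1}N\Big)\sum_v\big(\Pi_{x^j(v)}-\Pi_{x^{j-1}(v)}\big)\psi
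=\sum_{v,e}\nabla_e\Gamma_v\,\nabla_eF_v.
\end{equation}
Call the pair $(v,e)$ {\it bad} if $e$ meets $x^{j-1}(v)$, and {\it good}
otherwise. Each $v$ and each $e$ belongs to $O(1)$ bad pairs.

For a bad pair, the values of $F_v$ at the endpoints of $e$ are $\Pi_x\psi$ and
$\Pi_{x'}\psi$, where $x$ and $x'$ are $j$-tuples in the ball of radius $r$ about
$v$. They differ by a permutation of this ball, and such a permutation is a
product of $O(1)$ transpositions along edges in the ball. By \eqref{rules},
$\|\nabla_eF_v\|^2$ is thus bounded by a constant times the part of $\E(\psi)$
that comes from the ball. By the Cauchy--Schwarz inequality and \eqref{greenid},
the bad pairs contribute $O((N\rho_G\E(\psi))^{1/2})$ to \eqref{double}.

Now fix an edge $e$ from $y$ to $y'$. If $(v,e)$ is good, then
$\nabla_eF_v=T_v(\tau_e\psi-\psi)$, where $T_v=\Pi_{(x^{j-1}(v),y)}$. Let
$a_v=\nabla_e\Gamma_v$, and let $T=\sum'a_vT_v$, where the prime indicates that
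we sum over the good pairs. Whenever $x^{j-1}(v)$ and $x^{j-1}(v')$ are disjoint,
$T_vT_{v'}^*$ is one and the same contraction $B$, and for each $v$ there are
$O(1)$ other $v'$. Hence
$$
\|T\|^2=\|TT^*\|\le\Big|\sideset{}{'}\sum a_v\Big|^2
+\sideset{}{'}\sum_{v,v'}|a_va_{v'}|\,\|T_vT_{v'}^*-B\|
\lesssim\Big|\sideset{}{'}\sum a_v\Big|^2+\sum_v|a_v|^2.
$$
Since $\sum_va_v=0$, the sum $\sum'a_v$ is minus a sum of $O(1)$ of the $a_v$.
Thus $\|T\|^2\lesssim\sum_v|a_v|^2$, and the good pairs contribute at most a
constant times
$$
\sum_e\Big(\sum_v|\nabla_e\Gamma_v|^2\Big)^{1/2}\|\tau_e\psi-\psi\|
\le\big(N\rho_G\,\E(\psi)\big)^{1/2}.
$$
This proves \eqref{step}.
\end{proof}

\section{Proof of Theorem A and consequences}\label{proofA}

Throughout this section $h$ is ferromagnetic. Since $G$ is large and has bounded
degrees, each vertex is the starting point of a geodesic with $r$ vertices.
Moreover, each edge is the first edge of a self-avoiding path with $r$ vertices:
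take a distant vertex and continue from the closer endpoint along a geodesic.
By \eqref{ferro}, $(1-\tau_{12})^2\lesssim h$, and so
\begin{equation}\label{dominate}
\E(\psi)\lesssim\la H_G\psi,\psi\ra.
\end{equation}
The number of paths is comparable to $N$, so
\begin{equation}\label{onsym}
\la H_G\psi,\psi\ra\asymp N\|\Phi_N\psi\|^2,\qquad\psi\in\Sym^NV.
\end{equation}
It follows that $\Ker H_G=K_N$. Notice also that
\begin{equation}\label{rho}
1\lesssim\rho_G\le1/\lambda_G\le N\rho_G.
\end{equation}

We need the main theorem of \cite{CLR}, which states that the interchange process
on $G$ has spectral gap $\lambda_G$. Equivalently,
$\sum_e(1-\tau_e)\ge\lambda_G(1-\Pi)$ in every unitary representation of the
symmetric group. Thus
\begin{equation}\label{aldous}
2\lambda_G\|\psi-\Pi\psi\|^2\le\E(\psi).
\end{equation}

\begin{proof}[Proof of Theorem A]
The first statements about $c$ are contained in Lemma~\ref{basic} and
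Theorem~\ref{division}.

We begin with the lower bound. Let $\psi\perp K_N$; then also
$\Pi\psi\perp K_N$. If $I=0$, then $\Pi\psi=0$. Otherwise \eqref{sing} and
Theorem~\ref{division} give
$$
\|\Pi\psi\|^2\lesssim N^c\|(h^{1/2}\otimes1)\Pi\psi\|^2.
$$
Choose paths $x(v)$ as in Proposition~\ref{green}. Since
$(h^{1/2}\otimes1)\Pi_{x(v)}=\Pi_{x(v)}h^{1/2}_{x(v)}$, we have
$$
\Big\|(h^{1/2}\otimes1)\frac1N\sum_v\Pi_{x(v)}\psi\Big\|^2
\le\frac1N\sum_v\|h^{1/2}_{x(v)}\psi\|^2\le\frac1N\la H_G\psi,\psi\ra.
$$
By Proposition~\ref{green}, \eqref{dominate}, and \eqref{rho} we conclude that
$\|\Pi\psi\|^2\lesssim\rho_GN^{c-1}\la H_G\psi,\psi\ra$. Together with
\eqref{aldous} this shows that
$$
\gamma_G\gtrsim\min\big(\lambda_G,\ N^{1-c}/\rho_G\big).
$$
By \eqref{rho} the minimum is $\lambda_G$ if $c=1$, and $N^{1-c}/\rho_G$ if
$c\ge2$. These are the lower bounds in (ii) and (iii).

\smallskip

We turn to the upper bounds. If $I\ne0$, as is the case in (i) and (iii), then
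$\gamma_G\lesssim N^{1-c}$ by \eqref{onsym}, \eqref{sing}, and
Theorem~\ref{division}. In (ii) and (iii) the scheme $X$ has a nonzero Zariski
tangent vector. This means that there are orthonormal $v,\xi\in V$ such that $h$
annihilates both $v^{\otimes r}$ and the derivative of $(v+s\xi)^{\otimes r}$ at
$s=0$. Let $\xi_x$ be the product state with $\xi$ at $x$ and $v$ elsewhere, and
consider the spin wave $\psi=\sum\phi(x)\xi_x$, where $\phi$ is a normalized
eigenfunction of the Laplacian with eigenvalue $\lambda_G$. Then $\|\psi\|=1$ and
$\Pi\psi=0$, so $\psi\perp K_N$. For each path $x=(x_1,\ldots,x_r)$,
$$
h_x^{1/2}\psi=h_x^{1/2}\sum_i\big(\phi(x_i)-\phi(x_1)\big)\xi_{x_i}.
$$
Hence $\gamma_G\le\la H_G\psi,\psi\ra\lesssim\sum_e|\nabla_e\phi|^2=\lambda_G$.

\smallskip

The lower bound in (i) follows by a standard argument, cf.\ \cite{FNW,Na,HL}. Let
$v_1,\ldots,v_s$ be unit vectors that represent the points of $X$, and take
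$0<\eta<1$ with $|\la v_i,v_j\ra|\le\eta$ for $i\ne j$. For large $k$, $I_k$
consists of all forms that vanish at these points, so $K_k$ is spanned by the
$v_i^{\otimes k}$.

Fix a large $b$ and split $G$ into connected blocks with between $b$ and
$(\Delta+1)b$ vertices. To do so, repeatedly cut off from a rooted spanning tree
a minimal branch with at least $b$ vertices, and add what finally remains to the
last block. For a connected union $\alpha$ of blocks, let $Q_\alpha$ be the
projection onto the ground space $K_{|\alpha|}$ of the induced subgraph, tensored
with the identity outside $\alpha$, and let $P_\alpha=1-Q_\alpha$. Let
$H'=\sum P_\alpha$, where $\alpha$ runs over the unions of two adjacent blocks.
Then $\Ker H'=K_N$. Only finitely many subgraphs occur, up to isomorphism, so
$H'\le C_bH_G$.

For a block $B$, let $q_i^B$ be the projection onto $v_i^{\otimes B}$. If $\alpha$
consists of at most three blocks, then
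$Q_\alpha=\sum_i\prod_{B\subset\alpha}q_i^B+O(\eta^b)$, and
$q_i^Bq_j^B=O(\eta^b)$ for $i\ne j$. If two pairs $\alpha$ and $\alpha'$ share a
block, it follows that
$$
\|Q_\alpha Q_{\alpha'}-Q_{\alpha\cup\alpha'}\|\le C\eta^b.
$$
The range of $Q_{\alpha\cup\alpha'}$ is the intersection of the ranges of
$Q_\alpha$ and $Q_{\alpha'}$, so by \cite[Lemma~6.3]{FNW} this implies that
$P_\alpha P_{\alpha'}+P_{\alpha'}P_\alpha\ge-C\eta^b(P_\alpha+P_{\alpha'})$. For
disjoint pairs the projections commute, and each pair shares a block with $O(b)$
others. Thus $(H')^2\ge(1-C'b\eta^b)H'\ge H'/2$ if $b$ is large enough, and so
$\gamma_G\ge1/(2C_b)$.

\smallskip

Finally, let $c\ge2$ be rational and let $X$ be the surface in
Proposition~\ref{realize}. After a sufficiently high Veronese embedding, its
radical homogeneous ideal in its linear span is generated by quadrics, see, e.g.,
\cite{ERT}. Let $h$ be the orthogonal projection in $V\otimes V$ whose kernel is
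spanned by the $v\otimes v$ with $[v]\in X$. Then $h$ is ferromagnetic, and its
ideal is generated by all quadrics that vanish on $X$. Hence it is the radical
ideal of $X$, and the division exponent is $c$ by Lemma~\ref{basic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lattice}]
On a box or a torus the eigenvalues of the Laplacian are comparable to
$|k|^2/L^2$, where $k$ runs over a cube of side $L$ in $\Z^D$ that contains the
origin. Hence $\lambda_G\asymp L^{-2}$, and $\rho_G$ is of order $L$, $\log L$,
and $1$ for $D=1$, $D=2$, and $D\ge3$, respectively. The estimates now follow from
Theorem~A, as does the occurrence of each rational $z=D(c-1)\ge D$. The values
$z=0$ and $z=2$ are attained with $r=2$ when $X$ is two points in $\P^1$ and when
$X=\P^1$.
\end{proof}

It remains to verify that $\gamma_G\lesssim1/(N\rho_G)$ in Example~\ref{node}. Let
$e_0,e_1,e_2$ be the standard basis of $\C^3$, and let $\psi_{xy}$ be the product
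state with $e_0$ at $x$, $e_2$ at $y$, and $e_1$ elsewhere. It is orthogonal to
$K_N$, since the associated form $z_0z_2z_1^{N-2}$ is in $I$. On the torus, the
function $\phi=\Gamma_0(0)-\Gamma_0$ vanishes at $0$, and by \eqref{greenid} both
its mean value and $\sum_e|\nabla_e\phi|^2$ are equal to $\rho_G$. Let
$\psi=\sum_{x\ne y}\phi(x-y)\psi_{xy}$. Then $\|\psi\|^2\ge N^2\rho_G^2$. Since
$h$ annihilates $e_1\otimes e_i+e_i\otimes e_1$ for all $i$, and $\phi(0)=0$, we
have $\la H_G\psi,\psi\ra\lesssim N\sum_e|\nabla_e\phi|^2=N\rho_G$, and the
estimate follows.

\section{Proof of Theorem B and variations}\label{proofB}

We first consider bosons, that is, the restriction of $H_N$ to the invariant
subspace $\Sym^NV$. There
$$
\la H_N\psi,\psi\ra=\frac{N!}{(N-r)!}\|\Phi_N\psi\|^2,
$$
so by \eqref{sing} and Theorem~\ref{division} we have

\begin{thm}\label{bosons}
Let $h\ge0$ be an operator on $V^{\otimes r}$ whose ideal is nonzero, and let $X$
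be its scheme. Then, for large $N$, the smallest positive eigenvalue of $H_N$ on
$\Sym^NV$ is comparable to $N^{r-c(X)}$.
\end{thm}

The general case is reduced to this one by purification, a device that is familiar
from quantum de Finetti theorems, cf.\ \cite{CKMR}.

\begin{proof}[Proof of Theorem B]
Let $\widehat V=\End V$ with the Hilbert--Schmidt norm, so that
$\widehat V^{\otimes N}=\End(V^{\otimes N})$. Let $\hat h\ge0$ be left
multiplication by $h$ on $\widehat V^{\otimes r}$. Its ideal is generated by the
entries of $h\,T^{\otimes r}$, and it is nonzero, as we see by taking $T=1$. The
associated Hamiltonian $\widehat H_N$ is left multiplication by $H_N$, so each of
its eigenvalues is an eigenvalue of $H_N$. Moreover, $\Sym^N\widehat V$ consists
of the operators that commute with all permutations, and hence it contains the
spectral projections of $H_N$. These are eigenvectors of $\widehat H_N$. The
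restriction of $\widehat H_N$ to $\Sym^N\widehat V$ thus has exactly the same set
of eigenvalues as $H_N$, and we can apply Theorem~\ref{bosons} to $\hat h$.
\end{proof}

\begin{remark}
For $r=2$, the exponents $2-c$ that occur in Theorem~B are precisely $2$, $1$, and
the rational numbers $\le0$. There are no others by Lemma~\ref{basic}, and $h=1$
gives $2$. If $h$ is ferromagnetic, then $H_N\gtrsim N$ on the orthogonal
complement of $\Sym^NV$, by \eqref{aldous} for the complete graph. For $I\neq 0$
the exponent is therefore $2-c(X)$ by Theorem~\ref{bosons}, and the examples in
Section~\ref{proofA} give the remaining values.
\end{remark}

\def\listing#1#2#3{{\sc #1}:\ {\it #2},\ #3.}

\end{document}
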